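# Generic uniqueness for the fractional Calderón and Gel'fand problems with disjoint data or one passive measurement

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension at least two, a generic smooth metric is determined, among all closed Riemannian manifolds, by fractional, heat or wave measurements between any two nonempty open sets. The sets may be arbitrarily small and far apart. A generic metric and a generic unknown initial state are also determined together by a single observation on any open set, among all pairs that excite every mode. The proofs rest on two results of independent interest. First, generic metrics have no exponentially localized eigenfunctions along a sequence of frequency scales. Second, a correspondence of eigenfunctions that is the identity on an open set, and is subexponentially bounded in both directions along such a sequence, comes from an isometry.

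## 1. Introduction

A *closed* manifold is smooth, compact, connected, without boundary and of dimension $n\ge2$. We write $L=-\Delta_g$, $E_\lambda$ for its real eigenspaces and $P_\lambda$ for the projections onto them. Primes refer to a second manifold $(M',g')$. We say that $M'$ *contains* an open set $R\subset M$ if a smooth open embedding $R\to M'$ is given.

### Previous results

When sources and observations share an open set, the manifold is determined by wave data [BK, HLOS] and by fractional data [FGKU], even in the presence of an unknown potential [FKU2]. Rüland's proof [Rü] of the theorem of [FGKU] first recovers a Poisson kernel between two separated sets, and then lets these sets vary. Does one pair suffice, with sources in $S$ and receivers in $R$? This is the disjoint data problem, studied for waves by Lassas and Oksanen [LO].

The known answers depend on the quantity
$$m_g(\omega,\mu)=\inf\{\|\phi\|_{L^2(\omega)}:\ \phi\in E_\lambda,\ \lambda\le\mu^2,\ \|\phi\|_{L^2(M)}=1\}.$$
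For every nonempty open set $\omega$ one has the Donnelly–Fefferman bound [DF]
$$m_g(\omega,\mu)\ge e^{-C(1+\mu)},\tag{1}$$
and the exponential rate is attained on the round sphere.

Following [LO], Lassas, Nursultanov, Oksanen and Ylinen [LNOY] proved uniqueness among manifolds with $m_g(S,\mu)\ge c>0$. The best previous result is due to Ylinen [Y]. He assumes
$$m_g(\omega,\mu)\ge c\,e^{-C\mu^{\theta}}\quad\text{for all }\mu,\text{ with some }\theta<1.\tag{2}$$
He proves uniqueness among manifolds satisfying (2) for $\omega=R$, and among all closed manifolds if $g$ satisfies (2) for both $S$ and $R$. He also shows that uniqueness can fail without such a hypothesis. Bounds like (2) are known in special situations, for example under geometric control or on Anosov surfaces [DJN]. These results leave open whether uniqueness is typical.

For a passive measurement of a freely evolving wave, the observer sees eigenfunctions on $R$ without their normalization. Such data are known to determine the manifold under nontrapping and antipodal conditions on $R$ [FKU1]. Passive recovery of potentials is studied in [FK].

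### New results

Spaces of metrics and functions carry the $C^\infty$ topology. A set is *residual* if it contains a countable intersection of open dense sets. In particular it is dense.

**Theorem 1 (disjoint data).** *Every closed manifold $M$ carries a residual set $\mathcal G(M)$ of metrics with the following property. Let $g\in\mathcal G(M)$, let $S,R\subset M$ be any nonempty open sets, and let $(M',g')$ be any closed Riemannian manifold containing $S$ and $R$. Suppose that one of the following holds.*

- *(W) For each source in $C_c^\infty((0,\infty)\times S)$, the two waves with zero initial data agree on $(0,\infty)\times R$.*
- *(H) $e^{-tL}f=e^{-tL'}f$ on $R$ for all $t>0$ and $f\in C_c^\infty(S)$.*
- *(F) $S\cap R=\emptyset$ in both manifolds, $g=g'$ on $S\cup R$, and, for one $s$ with $0<|s|<1$, $L^sf=(L')^sf$ on $R$ for all $f\in C_c^\infty(S)$ of mean zero.*

*Then there is an isometry $(M,g)\to(M',g')$ that is the identity on $S$ and on $R$.*

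The two signs of $s$ correspond to the two measurement maps in [Rü].

Call a function *nondegenerate* if it is orthogonal to no nonconstant eigenfunction. Let $X_S$ be either the space of real smooth functions supported in $\overline S$, or its subspace of functions with mean zero. The case $S=M$ is allowed.

**Theorem 2 (one passive measurement).** *Let $g\in\mathcal G(M)$ and let $S$ be nonempty and open. There is a residual set of nondegenerate $f\in X_S$ with the following property. Let $R\subset M$ be any nonempty open set, $(M',g')$ any closed Riemannian manifold containing $R$, and $f'\in C^\infty(M';\mathbb R)$ any nondegenerate function. Suppose that one of the following holds on $R$.*

- *$\cos(t\sqrt L)f=\cos(t\sqrt{L'})f'$ for all $t>0$.*
- *$e^{-tL}f=e^{-tL'}f'$ for all $t>0$.*
- *$g=g'$, $f=f'$ and $L^sf=(L')^sf'$ for one $s$ with $0<|s|<1$, where $f,f'$ have mean zero if $s<0$.*

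*Then there is an isometry $J:(M,g)\to(M',g')$ with $J|_R=\mathrm{id}$ and $f=f'\circ J$.*

Some condition on $f'$ is necessary. For small $R$, lifting $(g,f)$ to a finite cover does not change the data.

Both theorems follow from the next two.

**Theorem 3 (generic absence of tunnelling).** *For a residual set $\mathcal G(M)$ of metrics $g$, the spectrum is simple and there is a sequence $\mu_j\to\infty$ such that*
$$m_g(\omega,\mu_j)\ge e^{-o(\mu_j)}\tag{3}$$
*for every nonempty open set $\omega\subset M$.*

**Theorem 4 (rigidity).** *Let $(M,g)$ and $(M',g')$ be closed, with the same eigenvalues and a common nonempty open set $R$. Let $T_\lambda:E_\lambda\to E'_\lambda$ be linear bijections with $(T_\lambda\phi)|_R=\phi|_R$. Suppose that, along some sequence $\mu_j\to\infty$,*
$$\max_{\lambda\le\mu_j^2}\big(\|T_\lambda\|+\|T_\lambda^{-1}\|\big)\le e^{o(\mu_j)}.$$
*Then there is an isometry $J:M\to M'$ with $J|_R=\mathrm{id}$ and $T_\lambda\phi=\phi\circ J^{-1}$.*

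Theorem 4 allows one to replace (2) by the weaker condition (3); see Remark 4.2. Both improvements, the rate $o(\mu)$ and the passage to a sequence, are needed to apply Theorem 3. Section 6 shows that $o(\mu)$ cannot be replaced by $\varepsilon\mu$ for any fixed $\varepsilon>0$.

Genericity here is in the sense of Baire. We make no claim about random metrics, manifolds with boundary, or wave data on finite time intervals.

## 2. Quoted results

Besides standard elliptic and spectral theory, we use the following.

**(Q1) Propagation of smallness** [LM, Theorem 2.1]. Let $\operatorname{div}(a\nabla U)=0$ in a bounded domain $\Omega$, with $a$ symmetric, uniformly elliptic and Lipschitz. Let $E,K\subset\Omega$ be at distance at least $\rho>0$ from $\partial\Omega$, with $|E|\ge m>0$. Then
$$\sup_K|U|\le C(\sup_E|U|)^\alpha(\sup_\Omega|U|)^{1-\alpha}.$$
The constants $C$ and $\alpha\in(0,1)$ depend only on $\Omega,\rho,m$ and the ellipticity and Lipschitz constants. Applied to $\phi(x)\cosh(\sqrt\lambda\,y)$ along chains of balls, this also gives (1) with $C$ locally uniform in $g$.

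**(Q2) Generic metrics.** Metrics with simple spectrum form a residual set [U]. Bumpy metrics, whose closed geodesics are all nondegenerate, are dense [A]. For a bumpy metric the periodic geodesics have measure zero. Hence, by [DG], the number of eigenvalues below $\lambda$ is
$$c_n\operatorname{Vol}(M)\lambda^{n/2}+o(\lambda^{(n-1)/2}).$$

**(Q3) Tataru's Carleman estimate** ([T]; see also [LL, Sections 2–3]). Put $\Box=\partial_t^2+L$ and $G_a(t)=(4\pi a)^{-1/2}e^{-t^2/4a}$. All convolutions are in $t$. Let $\Psi$ be smooth near $z_0\in\mathbb R\times M$, with $\Psi(z_0)=0$ and $|\partial_t\Psi|\ne|\nabla_x\Psi|$ at $z_0$. In local coordinates there are a real quadratic polynomial $\Phi$ with $\Phi(z_0)=0$, a ball $\mathcal B$ centred at $z_0$, and constants $\varepsilon_0,a_0,C,\tau_0>0$ with the following properties. One has $\Phi<0$ on $(\mathcal B\cap\{\Psi\le0\})\setminus\{z_0\}$, and
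$$\|G_{\varepsilon_0/\tau}*(e^{\tau\Phi}w)\|_{L^2}\le C\|e^{\tau\Phi}\Box w\|_{L^2}+Ce^{-2a_0\tau}\big\|e^{\tau\Phi}(|w|+|\nabla_{t,x}w|)\big\|_{L^2}\tag{4}$$
for $w\in C_c^\infty(\mathcal B)$ and $\tau\ge\tau_0$. This is a weakened form of the usual estimate, combined with the usual convexification of $\Psi$.

## 3. Unique continuation for waves of subexponential size

Under the hypothesis of Theorem 4, the series $\sum T_\lambda P_\lambda v$ is not known to be a distribution, even for smooth $v$. We show that its regularizations nevertheless have a well-behaved support.

Let $h$ run through a sequence tending to $0$. A *tempered wave* is a family of smooth solutions of $\Box u_h=0$ such that $\|u_h\|_{C^k(\mathbb R\times M)}\le e^{o(1/h)}$ for each $k$. A point is *quiet* if it has a neighbourhood $O$ such that, for some $K,c>0$,
$$|G_{Kh}*u_h|\le e^{-c/h}\quad\text{on }O\text{ for all small }h.$$

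We record two simple facts.

- Since $G_a*G_b=G_{a+b}$ and Gaussian tails are exponentially small, the bound persists for every larger $K$ on every $O'\Subset O$, with a new $c$. In particular $u_h$ and $G_{Kh}*u_h$ have the same quiet points.
- By interpolation, an exponentially small $L^2(O)$ norm implies exponentially small $C^1(O')$ norms. Hence one $K$ gives $C^1$ smallness on any given compact set of quiet points.

**Lemma 3.1.** *Let $\Psi$ and $z_0$ be as in (Q3). If all points near $z_0$ with $\Psi>0$ are quiet, then $z_0$ is quiet.*

The complex-analytic step below follows the scheme of Laurent and Léautaud [LL].

*Proof.* Shrink $\mathcal B$ so that $|\Phi|\le a_0$ on it and $\mathcal B\cap\{\Psi>0\}$ is quiet. Take $\chi\in C_c^\infty(\mathcal B)$ equal to $1$ near $z_0$. For small $\delta\in(0,a_0]$, the compact set $\operatorname{supp}\nabla\chi\cap\{\Phi\ge-\delta\}$ lies in $\{\Psi>0\}$. After one regularization, we may assume that $|u_h|+|\nabla u_h|\le e^{-c/h}$ on that set.

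Put $\kappa=c/(a_0+\delta)$. Applying (4) to $\chi u_h$ with $\tau=\zeta/h$ gives
$$\|G_{\varepsilon_0h/\zeta}*(e^{\zeta\Phi/h}\chi u_h)\|_{L^2}\le e^{(-\delta\zeta+o(1))/h},\qquad \tau_0h\le\zeta\le\kappa.\tag{5}$$

Let $K$ be large, $t_1\in\mathbb R$ and $\|b\|_{L^2_x}=1$. Consider the entire function
$$F(\zeta)=\iint G_{Kh}(t_1-t)\,b(x)\,e^{\zeta\Phi/h}\chi u_h\,dt\,dx.$$
All bounds below are uniform in $t_1$ and $b$. For $\operatorname{Re}\zeta\ge0$,
$$h\log|F(\zeta)|\le a_0\operatorname{Re}\zeta+o(1).\tag{6}$$
For $2\varepsilon_0/K\le\zeta\le\kappa$, write $G_{Kh}=G_{Kh-\varepsilon_0h/\zeta}*G_{\varepsilon_0h/\zeta}$. The first factor has $L^2$ norm $O(h^{-1/4})$, so (5) gives $h\log|F(\zeta)|\le-\delta\zeta+o(1)$.

Set $\eta=3\varepsilon_0(a_0+\delta)/K$. For small $h$, the subharmonic function
$$h\log|F(\zeta)|+\delta\operatorname{Re}\zeta-\eta$$
is at most $0$ on $[0,\kappa]\cup i\mathbb R$. It is at most $(a_0+\delta)\kappa$ on the right half of the disc $|\zeta|\le\kappa$. In each of the two quarter discs, the harmonic measure of the arc is at most $C\kappa^{-2}\operatorname{Re}\zeta\,|\operatorname{Im}\zeta|$ for $|\zeta|\le\kappa/2$, by odd reflection in both axes. Thus there is $\kappa_1>0$, independent of $K$, such that
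$$h\log|F(\zeta)|\le\eta-\tfrac\delta2\operatorname{Re}\zeta\qquad(|\zeta|\le\kappa_1,\ \operatorname{Re}\zeta\ge0).\tag{7}$$

For large $\beta$, put $\xi=\delta/(8\beta)$ and
$$Y(y)=\int_{-\infty}^{y+\delta/4}G_{\beta h}(r)\,dr=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=\xi}e^{(\beta\zeta^2+\zeta(y+\delta/4))/h}\,\frac{d\zeta}\zeta.$$
Then
$$\iint G_{Kh}(t_1-t)\,b\,Y(\Phi)\chi u_h\,dt\,dx=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=\xi}e^{(\beta\zeta^2+\delta\zeta/4)/h}F(\zeta)\,\frac{d\zeta}\zeta.\tag{8}$$
Write $\zeta=\xi+i\theta$, and consider $h\log|e^{(\beta\zeta^2+\delta\zeta/4)/h}F(\zeta)|$.

- For $|\zeta|\le\kappa_1$, it is at most $\eta-\delta^2/(64\beta)-\beta\theta^2$, by (7).
- For $|\zeta|>\kappa_1$, it is at most $-1-\beta\theta^2/2$, by (6), once $\beta$ is large.

Fix such a $\beta$, and then fix $K$ so that $\eta<\delta^2/(128\beta)$. Now (8) is exponentially small.

Choose a box $I\times\omega$ around $z_0$ on which $\chi=1$ and $\Phi\ge-\delta/8$. On this box $1-Y(\Phi)$ is exponentially small. If $\operatorname{supp}b\subset\omega$ and $t_1\in I'\Subset I$, the contribution of $t\notin I$ is exponentially small too. We may therefore replace $Y(\Phi)\chi$ by $1$ in (8). Thus $G_{Kh}*u_h$ is exponentially small in $L^2(I'\times\omega)$. ∎

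Let $\mathcal N$ be the closed set of points that are not quiet. With $\inf\emptyset=\infty$, define
$$Z=\{x:(0,x)\in\mathcal N\},\qquad \tau(x)=\inf\{|t|:(t,x)\in\mathcal N\}.$$

**Lemma 3.2.** *$\tau(x)=d(x,Z)$ for all $x\in M$.*

*Proof.* By Lemma 3.1, a smooth function $\Theta$ can have a local minimum on $\mathcal N$ only at points where $|\partial_t\Theta|=|\nabla_x\Theta|$.

Also, for $x_*\ne x_0$, the function $d(\cdot,x_0)$ is touched from above at $x_*$ by a smooth function with unit gradient. Indeed, take $d(\cdot,y)+d(y,x_0)$, where $y\neq x_*$ is close to $x_*$ on a minimizing geodesic from $x_0$.

Suppose that $d(x_0,Z)<\tau(x_0)$. Choose $a<1$ and $\varepsilon>0$ with $a\varepsilon+d(x_0,Z)<a\tau(x_0)$, and minimize
$$a\sqrt{t^2+\varepsilon^2}+d(x,x_0)$$
on $\mathcal N$. At a minimizer $(t_*,x_*)$ we have $|t_*|<\tau(x_0)$, so $x_*\ne x_0$. Replacing the distance by its smooth majorant gives a local minimum with $|\partial_t\Theta|<1=|\nabla_x\Theta|$. This is a contradiction.

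Suppose instead that $\tau(x_0)<d(x_0,Z)$. Choose $a<1$ and $\varepsilon>0$ with $\tau(x_0)+a\varepsilon<a\,d(x_0,Z)$, and minimize
$$|t|+a\sqrt{d(x,x_0)^2+\varepsilon^2}$$
on $\mathcal N$. At a minimizer $x_*\notin Z$, so $t_*\ne0$. If $x_*=x_0$, the function is smooth there; otherwise use the majorant. We get a local minimum with $|\nabla_x\Theta|<1=|\partial_t\Theta|$, again a contradiction. ∎

## 4. Rigidity and the inverse problems

Fix a nonempty open set $R_0\Subset R$. The two volume densities are comparable on $R_0$. Hence any bijections $T_\lambda$ preserving restrictions to $R$ satisfy
$$\|T_\lambda^{-1}\|\le \frac C{m_g(R_0,\sqrt\lambda)},\qquad\|T_\lambda\|\le \frac C{m_{g'}(R_0,\sqrt\lambda)}.\tag{9}$$
By (1), both norms are always at most $e^{C(1+\sqrt\lambda)}$.

### Proof of Theorem 4

*Step 1: distances to sets.* Write the assumed bound as $e^{\varepsilon_j\mu_j}$, with $\varepsilon_j\to0$ and $\varepsilon_j\ge1/\mu_j$. Put $h=h_j=(\mu_j\sqrt{\varepsilon_j})^{-1}$, so that $h\to0$. For large $j$,
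$$e^{-h\lambda}\|T_\lambda\|\le e^{\sqrt{\varepsilon_j}/h}\quad\text{for every eigenvalue }\lambda.$$
For $\lambda\le\mu_j^2$ this is the hypothesis. For $\lambda>\mu_j^2$ it follows from (9) and $h\lambda\ge\sqrt{\lambda/\varepsilon_j}$.

Let $0\ne v\in C^\infty(M)$. Since $\|P_\lambda v\|=O(\lambda^{-\infty})$, the families
$$u_h=\sum_\lambda e^{-h\lambda}\cos(t\sqrt\lambda)P_\lambda v,\qquad u_h'=\sum_\lambda e^{-h\lambda}\cos(t\sqrt\lambda)T_\lambda P_\lambda v$$
are tempered waves on $M$ and $M'$. They agree on $\mathbb R\times R$, so $\tau=\tau'$ on $R$.

For $u_h=G_h*\cos(t\sqrt L)v$ we have $Z=\operatorname{supp}v$. One inclusion follows by letting $h\to0$, and the other from finite speed of propagation. Lemma 3.2 now gives a nonempty closed set $Z'\subset M'$ with
$$d'(\cdot,Z')=d(\cdot,\operatorname{supp}v)\quad\text{on }R.$$
Shrink $\operatorname{supp}v$ to a point $p$ and take a Hausdorff limit along a subsequence. We obtain a closed set $Z'_p$ with $d'(\cdot,Z'_p)=d(\cdot,p)$ on $R$. The same holds with $M$ and $M'$ interchanged.

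*Step 2: distances to points.* We first observe:

(∗) If $d(\cdot,\tilde p)\ge d(\cdot,p)$ on $R$, with equality at some $x\in R\setminus\{p\}$, then $\tilde p=p$.

To see this, take $y\in R$ in the interior of a minimizing geodesic from $x$ to $\tilde p$. Then
$$d(x,y)+d(y,p)\le d(x,\tilde p)=d(x,p).$$
So the same initial segment continues to a minimizing geodesic from $x$ to $p$ of the same length. This proves (∗).

Given $p$, fix $x\in R\setminus\{p\}$ and let $q\in Z'_p$ be nearest to $x$. Then $d'(\cdot,q)\ge d(\cdot,p)$ on $R$, with equality at $x$. In the same way there is $\tilde p\in M$ with $d(\cdot,\tilde p)\ge d'(\cdot,q)$ on $R$, with equality at $x$. By (∗), $\tilde p=p$. Hence $d'(\cdot,q)=d(\cdot,p)$ on $R$.

By symmetry and (∗), $Jp=q$ defines a bijection satisfying
$$d'(x,Jp)=d(x,p)\qquad(x\in R,\ p\in M).\tag{10}$$
Its graph is closed, so it is continuous. Taking $p\in R$ shows that $J|_R=\mathrm{id}$ and $g=g'$ on $R$.

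*Step 3: isometry.* This step is classical; compare [HLOS]. Fix $p$. Choose $x\in R\setminus\{p\}$ outside the cut loci of $p$ and $Jp$, which are closed null sets.

For $p_1$ near $p$ we have $\exp_x^{-1}p_1=-\frac12\nabla_xd(x,p_1)^2$, and likewise in $M'$. Hence $J=\exp'_x\circ\exp_x^{-1}$ near $p$, and $J$ is smooth.

Differentiate (10) in $p$ and let $x$ vary. We find that $J^*$ maps an open piece of the unit cosphere at $Jp$ into the unit cosphere at $p$. Quadratic forms that agree on an open cone are equal, so $J$ is an isometry.

Finally, $T_\lambda\phi$ and $\phi\circ J^{-1}$ lie in $E'_\lambda$ and agree on $R$. They are equal by (1). ∎

### From fractional data to heat data

The next lemma is the moment argument of [FGKU], in the form used in [FKU2].

**Lemma 4.1.** *Let $0<s<1$, and let $u,u'$ be smooth. If $g=g'$, $u=u'$ and $L^su=(L')^su'$ on $R$, then $e^{-tL}u=e^{-tL'}u'$ on $R$ for all $t>0$.*

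*Proof.* The difference $w(t,x)$ solves the heat equation on $R$. Locally in $x$, it is bounded with all derivatives. These derivatives are $O(e^{-c/t})$ as $t\to0$, by finite speed of propagation and the formula $e^{-tL}=\int G_t(r)\cos(r\sqrt L)\,dr$.

The formula $L^s=\Gamma(-s)^{-1}\int_0^\infty(e^{-tL}-1)t^{-1-s}dt$ gives $\int_0^\infty w\,t^{-1-s}dt=0$. Apply $\Delta_g^k$ and integrate by parts to get
$$\int_0^\infty w\,t^{-1-s-k}dt=0\qquad(k\ge0).$$
So the integrable, exponentially decaying function $r^{s-1}w(1/r,x)$ has vanishing moments. Its Fourier transform is analytic and vanishes to infinite order at $0$. Thus $w=0$. ∎

### Proof of Theorem 1, assuming Theorem 3

Each hypothesis implies
$$(P_\lambda f)|_R=(P'_\lambda f)|_R\qquad(\lambda>0,\ f\in C_c^\infty(S)).\tag{11}$$
For (W) and (H), this is uniqueness of the coefficients of an almost periodic series or a Dirichlet series. For (F), apply Lemma 4.1 with exponent $|s|$, taking $u=f$ if $s>0$ and $u=L^sf$ if $s<0$. This gives (11) for $f$ of mean zero. Applying that case to $Lf=L'f$ removes the restriction.

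By (1), restriction to $R$ is injective on $E_\lambda$, and $P_\lambda:C_c^\infty(S)\to E_\lambda$ is onto. The same holds on $M'$. Hence the spectra agree, and $T_\lambda P_\lambda f=P'_\lambda f$ defines bijections that preserve restrictions to $R$. Put $T_01=1$.

Let $\lambda>0$, $\psi\in E'_\lambda$ and $f\in C_c^\infty(S)$. Then $\langle T_\lambda^*\psi,f\rangle_g=\langle\psi,f\rangle_{g'}$. Therefore
$$T_\lambda^*\psi=\varrho\,\psi\ \text{ on }S,\qquad\varrho=dV_{g'}/dV_g.\tag{12}$$
For a nonempty open set $S_0\Subset S$, this gives $\|T_\lambda\|\le C/m_g(S_0,\sqrt\lambda)$. Together with (9) and (3), it verifies the hypothesis of Theorem 4. No bound on $M'$ has been used.

We obtain an isometry $J$, and (12) becomes $\psi(Jy)=\varrho(y)\psi(y)$ for $y\in S$. This identity extends to all smooth $\psi$ of mean zero, which forces $Jy=y$. ∎

**Remark 4.2.** The proof uses (3) only for $S_0$ and $R_0$, along one sequence. By (9), one may instead assume (3) only for $R_0$, on both manifolds along a common sequence. If the metrics are known to agree on $S$ and $R$, one can take $S_0=S$ and $R_0=R$.

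### Proof of Theorem 2, assuming Theorem 3

We use the following elementary fact here and in Section 5.

(†) If $\ell_1,\dots,\ell_N$ are real affine functions on $[-1,1]^N$, then there is a point $s$ with $|\ell_k(s)|\ge|\partial_{s_k}\ell_k|/(2N)$ for all $k$.

Indeed, for uniformly random $s$, each inequality fails with probability at most $1/(2N)$.

Let $\phi_k$ be the normalized eigenfunctions of $g$. Let $\mathcal V_i$ be the open set of $f\in X_S$ such that, for some $j\ge i$,
$$|\langle f,\phi_k\rangle|>e^{-\mu_j/i}\quad\text{whenever }0<\lambda_k\le\mu_j^2.$$
To show that $\mathcal V_i$ is dense, take $\chi\in C_c^\infty(S)$ equal to $1$ on a nonempty open set $\omega$. Add to a given $f$ the function
$$e^{-\sqrt{\mu_j}}\sum_{0<\lambda_k\le\mu_j^2}s_kL(\chi^2\phi_k),\qquad|s_k|\le1.$$
It lies in $X_S$ and tends to $0$ in $C^\infty$ as $j\to\infty$. The $k$-th Fourier coefficient of the sum has slope at least
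$$e^{-\sqrt{\mu_j}}\lambda_1m_g(\omega,\mu_j)^2=e^{-o(\mu_j)}$$
in $s_k$. Now (†) and Weyl's law prove density.

Let $f\in\bigcap_i\mathcal V_i$. Since the spectrum is simple, $f$ is nondegenerate. As before, each hypothesis gives $P_\lambda f=P'_\lambda f'$ on $R$ for all $\lambda\ge0$. By nondegeneracy, these functions span $E_\lambda$ and $E'_\lambda$ when $\lambda>0$. So the spectra agree, and we may define $T_\lambda P_\lambda f=P'_\lambda f'$ and $T_01=1$.

Along a subsequence of $(\mu_j)$,
$$\|T_\lambda\|\le\frac{\|f'\|}{\|P_\lambda f\|}\le e^{o(\mu_j)}\qquad(0<\lambda\le\mu_j^2).$$
The inverses are bounded by (9) and (3). Theorem 4 gives $J$, and $P'_\lambda f'=(P_\lambda f)\circ J^{-1}$ for every $\lambda$. ∎

## 5. Generic absence of tunnelling

**Proposition 5.1.** *Let $g_0$ be bumpy, let $\omega_1,\dots,\omega_l$ be nonempty open sets, and let $\varepsilon>0$. There are metrics $g_\mu$, converging to $g_0$ in $C^\infty$ as $\mu\to\infty$, such that $m_{g_\mu}(\omega_i,\mu)\ge e^{-6\varepsilon\mu}$ for all $i$ and all large $\mu$.*

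*Proof of Theorem 3 from Proposition 5.1.* Let $(\omega_i)$ be a countable base of nonempty open sets. Let $\mathcal U_j$ be the set of metrics $g$ such that, for some $\mu\ge j$,
$$m_g(\omega_i,\mu)>e^{-\mu/j}\quad\text{for all }i\le j.$$
For fixed $\mu$, the function $g\mapsto m_g(\omega,\mu)$ is lower semicontinuous, by compactness of normalized eigenfunctions with bounded eigenvalue. So $\mathcal U_j$ is open. It is dense by (Q2) and the proposition. Let $\mathcal G(M)$ consist of the metrics in $\bigcap_j\mathcal U_j$ with simple spectrum. ∎

We prove the proposition with two conformal perturbations. The first separates the eigenvalues. The second scatters a part of each eigenfunction into each $\omega_i$. The difficulty is that nearby eigenvalues could cancel the scattered wave. We overcome it by constructing more independent beams than there are nearby eigenvalues.

A family of functions is *polynomially bounded* if each of its $C^k$ norms is $O(\mu^{C_k})$.

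### Conformal perturbations

Multiplication by $e^{n\sigma/2}$ is unitary from $L^2(dV_{e^{2\sigma}g})$ to $L^2(dV_g)$, and it preserves norms on subsets. It conjugates $-\Delta_{e^{2\sigma}g}$ to
$$H_\sigma=e^{-\sigma}(L+q_\sigma)e^{-\sigma},\qquad q_\sigma=-e^{-(n-2)\sigma/2}L\big(e^{(n-2)\sigma/2}\big).$$
As operators $H^2\to L^2$, we have $H_\sigma=L+W_\sigma+O(\|\sigma\|_{C^2}^2)$, where
$$W_\sigma u=-\sigma Lu-L(\sigma u)-\tfrac{n-2}2(L\sigma)u.$$
Moreover $|\langle(H_\sigma-L)u,u\rangle|\le C\|\sigma\|_{C^2}\langle(1+L)u,u\rangle$ for small $\sigma$. If $L\phi=\lambda\phi$, then
$$-W_\sigma\phi=(L-\lambda)(\sigma\phi)+(Q_\lambda\sigma)\phi,\qquad Q_\lambda=2\lambda+\tfrac{n-2}2L\ \ge\ 2\lambda.\tag{13}$$

### Step 1: separating the eigenvalues

The following lemma is an elementary Minami-type estimate. The use of interlacing is as in [CGK].

**Lemma 5.2.** *Let $B$ be a symmetric $m\times m$ matrix, and suppose that $\sum_{i=1}^pv_i\otimes v_i\ge c_0>0$. Let $s$ be uniform in $[0,1]^p$. The probability that $B+\sum s_iv_i\otimes v_i$ has two eigenvalues, counted with multiplicity, within distance $\rho$ is at most $mp^2\rho/c_0$.*

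*Proof.* The ordered eigenvalues $\nu_k(s)$ are Lipschitz and nondecreasing in each variable. By min–max, $\sum_i\partial_i\nu_k\ge c_0$ almost everywhere. So at almost every $s$, some $i$ satisfies $\partial_i\nu_k\ge c_0/p$.

Let $\beta$ be the value of $\nu_{k+1}$ when $s_i$ is replaced by $0$. Interlacing gives $\nu_k(s)\le\beta\le\nu_{k+1}(s)$. If $\nu_{k+1}(s)-\nu_k(s)\le\rho$, it follows that $\nu_k(s)\in[\beta-\rho,\beta]$.

Fix the other variables. The set of $s_i$ for which $\nu_k\in[\beta-\rho,\beta]$ and $\partial_i\nu_k\ge c_0/p$ has measure at most $p\rho/c_0$. Sum over $k$ and $i$. ∎

**Lemma 5.3.** *For large $\mu$ there is a metric $g_1$, with $g_1-g_0=O(\mu^{-\infty})$ in every $C^k$, whose eigenvalues in $(0,2\mu^2]$ are simple and each at distance at least $e^{-2\sqrt\mu}$ from the rest of the spectrum.*

*Proof.* Here $L=-\Delta_{g_0}$. Put $\eta=e^{-\sqrt\mu}$. Divide the eigenvalues, with multiplicity, into *clusters*: maximal strings with consecutive differences at most $\eta^{1/2}$. Consider the clusters that meet $(0,3\mu^2]$. They contain $O(\mu^n)$ eigenvalues in total, and each has diameter $O(\mu^n\eta^{1/2})$.

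For such a cluster $c$, let $V_c$ be its spectral subspace, $\Pi_c$ the projection onto $V_c$, and $\lambda_c$ one of its eigenvalues. Unit vectors in $V_c$ are polynomially bounded and have supremum norm at least $\operatorname{Vol}(M)^{-1/2}$. Hence there is a net $x_1,\dots,x_p$, with $p\le\mu^C$, such that
$$\sum_iu(x_i)^2\ge c_0\|u\|^2\quad\text{for all }c\text{ and }u\in V_c.$$
Let $v_{c,i}\in V_c$ represent evaluation at $x_i$. For an integer $N$ to be chosen, set
$$\sigma_{c,i}=-Q_{\lambda_c}^{-1}e^{-\mu^{-N}L}\delta_{x_i},\qquad\sigma=\eta\sum_{c,i}s_{c,i}\sigma_{c,i},\qquad s_{c,i}\in[0,1].$$
For fixed $N$, the function $\sigma/\eta$ is polynomially bounded.

Let $\phi_a,\phi_b$ be normalized eigenfunctions in the cluster $c$. By (13),
$$\langle W_{\sigma_{c,i}}\phi_a,\phi_b\rangle=\big(e^{-\mu^{-N}L}(\phi_a\phi_b)\big)(x_i)+O(\mu^{-\infty})=\phi_a(x_i)\phi_b(x_i)+O(\mu^{C-N}),\tag{14}$$
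with $C$ independent of $N$.

Let $H^\perp$ be the compression of $H_\sigma$ to $V_c^\perp$, and let $E=(1-\Pi_c)H_\sigma\Pi_c$. Then $\|E\|\le\mu^{C_N}\eta$. By min–max, the eigenvalues of $H_\sigma$ and $H^\perp$ below $5\mu^2$ move by at most $\mu^{C_N}\eta$ from their values at $\sigma=0$. So, for real $z$ within $\eta^{1/2}/4$ of the convex hull of $c$,
$$\|E^*(H^\perp-z)^{-1}E\|=O(\mu^{2C_N}\eta^{3/2}).$$
Counting negative eigenvalues of the Schur complement shows that the eigenvalues of $H_\sigma$ issuing from $c$ differ from those of $\Pi_cH_\sigma|_{V_c}$ by $\eta\,O(\mu^{-\infty})$.

By (14), these eigenvalues, divided by $\eta$, are within $O(\mu^{C-N})$ of the eigenvalues of
$$B_c+\sum_is_{c,i}\,v_{c,i}\otimes v_{c,i}.$$
Here $C$ is again independent of $N$. The matrix $B_c$ is the compression of $\eta^{-1}L+\sum_{c'\ne c,\,i}s_{c',i}W_{\sigma_{c',i}}$, so it does not depend on the variables $s_{c,i}$.

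Apply Lemma 5.2 conditionally to each cluster and sum the probabilities. There is a choice of $s$ for which all these matrices have gaps at least $\mu^{-C_1}$, with $C_1$ independent of $N$. Choose $N>C+C_1$. Gaps of $H_\sigma$ within a cluster then exceed $\eta^2$, and different clusters stay at least $\eta^{1/2}/2$ apart. Take $g_1=e^{2\sigma}g_0$. ∎

### Step 2: many beams with positive flux

**Lemma 5.4.** *Let $A,B$ be disjoint nonempty open subsets of $(M,g_0)$. For small $h$ there are an integer $N_h\ge ch^{1-n}$ and linear maps sending $a\in\mathbb C^{N_h}$ to complex functions*
$$u_a\in C^\infty(M),\qquad F_a\in C_c^\infty(A),\qquad\tilde F_a\in C_c^\infty(B)$$
*with the following properties. Uniformly for $|a|=1$, their $C^k$ norms are $O(h^{-C_k})$, and*
$$(L-h^{-2})u_a=F_a+\tilde F_a+O_{L^2}(h^\infty),\qquad|\operatorname{Im}\langle F_a,u_a\rangle|\ge1.$$

*Proof.* Choose a unit speed geodesic $\gamma$, minimizing on $[-2\delta,\ell+\delta]$, with $\gamma([-2\delta,2\delta])\subset A$ and $\gamma([\ell-2\delta,\ell+\delta])\subset B$. Use Fermi coordinates $(t,y)$ about $\gamma$. Let $\mathcal D\subset\{t=-\delta\}$ and $\Sigma\subset\{t=\ell/2\}$ be small discs centred on $\gamma$. For $z\in\mathcal D$, the function $\psi_z=d(\cdot,z)$ solves the eikonal equation in a thin tube over $0\le t\le\ell$. It is smooth there, jointly with $z$.

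Fix a real nonzero $b\in C_c^\infty(\Sigma)$ supported near $\gamma$. Solve the WKB transport equations along the rays from $z$, with value $b$ on $\Sigma$ for the leading amplitude and value $0$ for the others. Borel summation gives
$$U_z=e^{i\psi_z/h}b_z,\qquad(L-h^{-2})U_z=O(h^\infty),\qquad b_z|_\Sigma=b.$$
The amplitudes $b_z$ are uniformly bounded in $C^\infty$. If $\mathcal D$ and $\operatorname{supp}b$ are small, they vanish near the lateral boundary of the tube.

Let $z$ run through a maximal $Dh$-separated subset of $\mathcal D$, where $D$ is a large constant. Take $\chi\in C_c^\infty(0,\ell)$ equal to $1$ on $[\delta,\ell-\delta]$, and set
$$u_a=\chi(t)\sum_za_zU_z.$$
The commutator term $[L,\chi]\sum a_zU_z$ splits into $F_a$, supported in $A$, and $\tilde F_a$, supported in $B$. Green's formula on the part $t<\ell/2$ of the tube gives
$$-h\operatorname{Im}\langle F_a,u_a\rangle=\operatorname{Im}\sum_{z,z'}a_z\overline{a_{z'}}\,I_{zz'}+O(h^\infty),$$
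where
$$I_{zz'}=\int_\Sigma e^{i(\psi_z-\psi_{z'})/h}\,(ib\,\partial_\nu\psi_z+h\,\partial_\nu b_z)\,b\,dS.$$
Since $\partial_\nu\psi_z$ is close to $1$, we have $\operatorname{Im}I_{zz}\ge c_1>0$.

The points $\gamma(-\delta)$ and $\gamma(\ell/2)$ are not conjugate, so the mixed Hessian of $d$ on $\Sigma\times\mathcal D$ is invertible there. With the discs small enough, $|\nabla_\Sigma(\psi_z-\psi_{z'})|\ge c|z-z'|$. All derivatives of this phase are $O(|z-z'|)$. Integration by parts gives
$$|I_{zz'}|\le C\big(h/|z-z'|\big)^n.$$
Since $\dim\mathcal D=n-1$, the off-diagonal row and column sums are $O(D^{-n})$. For large $D$ we conclude that $|\operatorname{Im}\langle F_a,u_a\rangle|\ge c_1/(2h)\ge1$. ∎

### Step 3: coupling an eigenfunction to a distant set

From now on $L=-\Delta_{g_1}$, and inner products refer to $g_1$.

**Lemma 5.5.** *Let $\mu$ be large, and let $\phi$ be a normalized eigenfunction of $g_1$ with eigenvalue $\lambda\in[\mu,2\mu^2]$. For each $i$ there are real functions $F\in C_c^\infty(\omega_i)$ and $w\in C^\infty(M)$, both orthogonal to $\phi$, such that*
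$$(L-\lambda)w=F,\qquad\|\phi w\|_{L^2}\ge e^{-\varepsilon\mu}.$$
*They are polynomially bounded, uniformly in $\phi$.*

*Proof.* Cover $M$ by finitely many $g_0$-balls of a small fixed radius $r$. On one of them, $B=B(p,r)$, we have $\sup_B|\phi|\ge c$. For small $r$, the set $A=\omega_i\setminus\overline{B(p,3r)}$ is nonempty. Only finitely many pairs $(A,B)$ occur.

Apply Lemma 5.4 with $h=\lambda^{-1/2}$. Since $g_1-g_0=O(\mu^{-\infty})$, its conclusions hold for $g_1$, with $1/2$ in place of $1$.

By min–max, the number of eigenvalues of $g_1$ in $[\lambda-1,\lambda+1]$ is at most the number for $g_0$ in $[\lambda-2,\lambda+2]$. By (Q2) this is $o(h^{1-n})$, and hence less than $N_h$. So there is a unit vector $a$ such that $F_a$ is orthogonal to all the corresponding eigenfunctions of $g_1$.

Let $w_a=(L-\lambda)^{-1}F_a$, taken orthogonal to those eigenfunctions. It is polynomially bounded, and
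$$\langle F_a,u_a\rangle=\langle w_a,(L-\lambda)u_a\rangle=\langle w_a,F_a\rangle+\langle w_a,\tilde F_a\rangle+O(\mu^{-\infty}).$$
The term $\langle w_a,F_a\rangle$ is real. Therefore $|\langle w_a,\tilde F_a\rangle|\ge1/4$. Taking real or imaginary parts, we obtain $F$ and $w$ with $\sup_B|w|\ge\mu^{-C}$.

Both $v=\phi$ and $v=w$ solve $Lv=\lambda v$ on $B(p,3r)$. Apply (Q1) to the harmonic function $v(x)\cosh(\sqrt\lambda\,y)$ on $B(p,2r)\times(-2r,2r)$, rescaled by $1/r$. For every measurable $E\subset B$ with $|E|\ge|B|/4$, we get
$$\sup_B|v|\le Ce^{2r\sqrt\lambda}(\sup_E|v|)^\alpha(\sup_M|v|)^{1-\alpha}.$$
The exponent $\alpha$ is independent of small $r$ and large $\mu$. Since $\sup_B|v|\ge\mu^{-C}$ and $\sup_M|v|\le\mu^C$, it follows that $\sup_E|v|>e^{-4r\mu/\alpha}$.

So each of $|\phi|$ and $|w|$ exceeds $e^{-4r\mu/\alpha}$ on at least three quarters of $B$. Their product exceeds $e^{-8r\mu/\alpha}$ on at least half of $B$. It suffices to have chosen $r<\alpha\varepsilon/8$. ∎

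### Step 4: proof of Proposition 5.1

Let $\phi_k$ be the normalized eigenfunctions of $g_1$ with $0<\lambda_k\le2\mu^2$. Call a pair $\iota=(k,i)$ *dark* if $\|\phi_k\|_{L^2(\omega_i)}<e^{-2\varepsilon\mu}$. There are $O(\mu^n)$ dark pairs. By the locally uniform bound (1), each has $\lambda_k\ge\mu$ when $\mu$ is large.

For a dark pair take $F_\iota,w_\iota$ from Lemma 5.5, and put
$$D_\iota=\phi_kF_\iota+Q_{\lambda_k}(\phi_kw_\iota).$$
These functions are polynomially bounded. The first term has norm at most $\mu^Ce^{-2\varepsilon\mu}$, and the second has norm at least $2\lambda_ke^{-\varepsilon\mu}$. Thus $\|D_\iota\|\ge e^{-\varepsilon\mu}$. By (13), for every $\sigma$,
$$-\langle W_\sigma\phi_k,w_\iota\rangle=\langle\sigma,D_\iota\rangle.\tag{15}$$

Set $\sigma=e^{-3\varepsilon\mu}\sum_\iota s_\iota D_\iota$, with $|s_\iota|\le1$. By (†), we may choose $s$ so that
$$|\langle\sigma,D_\iota\rangle|\ge\mu^{-C}e^{-5\varepsilon\mu}\quad\text{for every dark pair }\iota.\tag{16}$$
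Define $g_\mu=e^{2\sigma}g_1$. Then $g_\mu\to g_0$ in $C^\infty$.

On the circle $|z-\lambda_k|=\frac12e^{-2\sqrt\mu}$, Lemma 5.3 gives $\|(L-z)^{-1}\|_{L^2\to H^2}\le e^{o(\mu)}$. Expand the Riesz projection of $H_\sigma$ on this circle in a Neumann series. The $k$-th eigenvalue of $H_\sigma$ is simple, and it has a normalized eigenfunction
$$\phi_k^\sigma=\phi_k-(L-\lambda_k)^{-1}(1-P_{\lambda_k})W_\sigma\phi_k+O_{L^2}(e^{-6\varepsilon\mu+o(\mu)}).$$
In particular $\|\phi_k^\sigma-\phi_k\|\le e^{-3\varepsilon\mu+o(\mu)}$.

If $(k,i)$ is not dark, then $\|\phi_k^\sigma\|_{L^2(\omega_i)}\ge\frac12e^{-2\varepsilon\mu}$. If $\iota=(k,i)$ is dark, then (15) and the orthogonality of $F_\iota,w_\iota$ to $\phi_k$ give
$$\langle\phi_k^\sigma,F_\iota\rangle=\langle\sigma,D_\iota\rangle+O(e^{-6\varepsilon\mu+o(\mu)}).$$
The function $F_\iota$ is polynomially bounded and supported in $\omega_i$. By (16), $\|\phi_k^\sigma\|_{L^2(\omega_i)}\ge e^{-6\varepsilon\mu}$.

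By min–max, this covers every eigenvalue of $g_\mu$ in $(0,\mu^2]$. The constant eigenfunction satisfies the bound trivially. ∎

This completes the proofs of Theorems 1–4.

## 6. The rate $o(\mu)$ is optimal

Nonuniqueness for disjoint data is due to Ylinen [Y]. We give a short self-contained example because we need its exponential rate to be arbitrarily small.

**Proposition 6.1.** *Let $n\ge2$ and $\varepsilon>0$. On $(\mathbb R/10\mathbb Z)\times\mathbb T^{n-1}$, let $S=\{|x|<0.1\}$ and $R=\{|x-8|<0.1\}$. Arbitrarily close to the flat metric there are two nonisometric metrics with the same data (W), (H) and (F). Both satisfy $m(I\times\mathbb T^{n-1},\mu)\ge e^{-\varepsilon\mu}$ for every nonempty open interval $I$ and all large $\mu$.*

*Proof.* Let $b\ge0$ be smooth on $\mathbb R/10\mathbb Z$, with support $[0.2,0.3]\cup[0.4,0.8]$ and with $b''\ne0$ on a dense subset of the support. For small $\beta>0$, set
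$$g_j=dx^2+f_j(x)^2d\theta^2,\qquad f_j=1+\beta\sum_{k\in I_j}b(x-k),$$
where $I_1=\{0,3,7,9\}$ and $I_2=\{0,4,7,8\}$.

*Equal data.* Consider a Fourier mode in $\theta$ with eigenvalue $\nu$, and let $z<0$. The equation $(L-z)u=0$ becomes a traceless first order system for $(u,f_j^{n-1}u')$. Let $A\in SL_2$ be its transfer matrix across a unit cell containing a bump. Let $D_t$ be the transfer matrix across a flat interval of length $t$, and put $D=D_1$. The transfer matrices $U_j$ from $0$ to $8$ and $V_j$ from $8$ to $10$ are
$$U_1=AD^3AD^2A,\quad V_1=AD,\qquad U_2=AD^2AD^3A,\quad V_2=DA.$$
For $|x|,|y|<0.1$, the jump condition shows that the periodic Green function from $y$ to $8+x$ equals
$$-e_1^{\mathsf T}D_xU_j(1-V_jU_j)^{-1}D_{-y}e_2=-e_1^{\mathsf T}D_x(U_j^{-1}-V_j)^{-1}D_{-y}e_2.$$
The identity $X^2+1=(\operatorname{tr}X)X$ in $SL_2$ gives
$$U_1+V_1=AD\big((D^2A)^2+1\big)=\operatorname{tr}(AD^2)\,AD^3A=\big((AD^2)^2+1\big)DA=U_2+V_2.$$
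Since $\operatorname{tr}V_1=\operatorname{tr}V_2$, we also have $\operatorname{tr}U_1=\operatorname{tr}U_2$. Hence
$$U_j^{-1}-V_j=\operatorname{tr}U_j-(U_j+V_j)$$
does not depend on $j$. The resolvents therefore agree from $S$ to $R$. So do all spectral projections, and hence all three kinds of data.

*No isometry.* Planes containing $\partial_x$ have curvature $-f_j''/f_j$. So the closure of the nonflat set is $X_j\times\mathbb T^{n-1}$, where $X_j=\operatorname{supp}(f_j-1)$. An isometry would match the components of these sets and their boundary tori. Distances between these tori equal distances on the circle. So a rotation or a reflection of the circle would carry $X_1$ to $X_2$.

A reflection is impossible, since in both sets each short interval has its nearest neighbour on the right. A rotation is impossible, since the cyclic gap sequences $(3,4,2,1)$ of $I_1$ and $(4,3,1,2)$ of $I_2$ differ.

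*The lower bound.* Fourier modes are orthogonal on $I\times\mathbb T^{n-1}$, so it suffices to treat one real mode $u$ with eigenvalue $\lambda\le\mu^2$. By the Rayleigh quotient, $k^2:=\lambda-\nu/\max f_j^2\ge0$. The function $v=f_j^{(n-1)/2}u$ solves
$$v''=(-k^2+q)v,\qquad|q|\le Ca^2,\qquad a=1+\sqrt\beta\,\mu.$$
The energy $\mathcal E=(v')^2+(k^2+a^2)v^2$ satisfies $|\mathcal E'|\le Ca\,\mathcal E$. Gronwall's inequality and an interior estimate on $I$ give
$$\int v^2\le Ce^{Ca}\min\mathcal E\le C_I(1+\mu)^4e^{Ca}\int_Iv^2.$$
Choose $\beta$ so that $C\sqrt\beta<\varepsilon$. ∎
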